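# Universal dynamics near homoclinic tangencies to resonant saddles, and in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gonchenko and Ovsyannikov showed that, near a homoclinic tangency to a three-dimensional saddle with multipliers $\lambda,-\lambda,\gamma$ and $|\lambda^2\gamma|=1$, return maps approximate the three-dimensional Hénon map. We show that every such diffeomorphism lies in the closure of an open set in which the return maps of a $C^r$-generic diffeomorphism approximate *every* orientation-preserving embedding of the 3-ball, for $2\le r\le\infty$. This follows from a theorem valid in all dimensions $n\ge3$. It extends Turaev's theorem on the absolute Newhouse domain of surface diffeomorphisms, and it is a $C^r$ counterpart of the $C^1$ theorem of Bonatti and Díaz.

## 1. Introduction

Let $M$ be a closed manifold of dimension $n\ge3$, let $r\in\{2,3,\dots,\infty\}$, and let $\mathbb B\subset\mathbb R^n$ be the closed unit ball.

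A *renormalized iterate* of $f\in\mathrm{Diff}^r(M)$ is a map $\psi^{-1}f^N\psi|_{\mathbb B}$, where $\psi:\mathbb R^n\to M$ is a $C^r$ embedding with $f^N(\psi\mathbb B)\subset\psi(\mathbb R^n)$. Its *track* is $\bigcup_{i=0}^Nf^i(\psi\mathbb B)$. We call $f$ **$C^r$-universal** if, for every nonempty open set $\mathcal V$ of orientation-preserving $C^r$ embeddings $\mathbb B\to\mathbb R^n$ and every $m$, it has $m$ renormalized iterates in $\mathcal V$ with pairwise disjoint tracks. This is the definition of [T], strengthened by the disjointness requirement.

A **periodic spot** is an $n$-dimensional ball $D$ such that $D,\dots,f^{N-1}D$ are disjoint and $f^N|_D=\mathrm{id}$.

We order the multipliers of a periodic saddle $P$ by $|\mu_1|\le\dots\le|\mu_n|$ and put $J(P)=|\mu_1\cdots\mu_n|$. A *class* is an equivalence class of homoclinically related saddles.

### Previous results

Gonchenko and Ovsyannikov [GO] consider a quadratic homoclinic tangency, subject to further nondegeneracy conditions, to a fixed point with multipliers $\lambda,-\lambda,\gamma$ and $J=1$. They prove that rescaled return maps in a three-parameter unfolding converge to the Hénon map
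$$(x,y,z)\mapsto(y,z,M_1+Bx+M_2y-z^2),$$
and deduce the birth of discrete Lorenz attractors. The same limit map has been obtained for saddle-foci [GMO], for heteroclinic cycles [GST], and for double multipliers and other degeneracies; see [O].

To my knowledge, the best results on generic universality in the full space of diffeomorphisms are the following.

- Bonatti and Díaz [BD] proved local genericity in dimension 3, in the $C^1$ topology.
- Turaev [T] proved it for $r\ge2$, in dimension 2.
- Mints [M] and Mints–Turaev [MT] work in any ambient dimension, including the analytic case. They obtain all *one- or two-dimensional* dynamics, not necessarily invertible.

Universal maps exist near the identity in every dimension [T, BGH], but this does not give an open set in which they are dense. At the level of first derivatives, Gourmelon [G] announced a $C^r$ description of the Lyapunov exponents that can appear near tangencies and homoclinic classes.

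### New results

**Theorem 1.** *Let $n=3$, and let $f\in\mathrm{Diff}^r(M)$ have a homoclinic tangency to a periodic saddle $O$ with*
$$|\mu_1|=|\mu_2|<1<|\mu_3|,\qquad J(O)=1.$$
*Then $f$ lies in the closure of an open subset of $\mathrm{Diff}^r(M)$ in which maps with a periodic spot are dense and $C^r$-universal maps are residual.*

This covers the resonant saddle of [GO], the saddle-focus and the double multiplier. No nondegeneracy of the tangency is assumed.

**Theorem 2.** *Let $n\ge3$. Suppose $f\in\mathrm{Diff}^r(M)$ has a class of saddles with stable dimension $s$ such that:*

- **(T)** *some saddle of the class has a homoclinic tangency;*
- **(F)** *for each $j\in\{1,\dots,n-1\}\setminus\{s\}$, some saddle of the class has $\mu_j=\overline{\mu_{j+1}}\notin\mathbb R$ and no other multiplier of this modulus;*
- **(V)** *the class contains a saddle with $J<1$ and a saddle with $J>1$.*

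*Then the conclusion of Theorem 1 holds for $f$. Such $f$ exist on every $M$, for every $1\le s\le n-1$.*

In particular, $n$-dimensional universal dynamics is locally $C^\infty$-generic on every closed manifold of dimension $n\ge3$. The hypotheses exclude the two standard obstructions to periodic spots: (T) and (F) exclude a dominated splitting, and (V) excludes uniform contraction or expansion of volume.

**Corollary 3.** *A generic map in these open sets has the following properties.*

1. *It has infinitely many attractors of each kind that occurs inside $\mathbb B$ for a nonempty open set of orientation-preserving embeddings.*
2. *For every $p\le n/2$, its renormalized iterates approximate every map $(X,Y)\mapsto(\Phi(X),0)$, where $X\in\mathbb R^p$ and $\Phi$ is an arbitrary $C^r$ map.*

For $n=3$, item 1 includes the discrete Lorenz attractors of the Hénon map [GOST] used in [GO], as well as Smale–Williams solenoids. Item 2 is $(p,r)$-universality in the sense of [MT], obtained there for $p\le2$ under different hypotheses.

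Our perturbations range over $\mathrm{Diff}^r(M)$. We make no claim about a fixed finite-parameter unfolding or about the analytic category.

### Quoted results and method

Besides standard hyperbolic theory and Sternberg's linearization theorem [S], we use two dynamical results.

**Newhouse theorem** ([GTS]; see also [PV, R] and [MT, §1.1]). *If a saddle $P$ of $f\in\mathrm{Diff}^r(M)$ has a homoclinic tangency, then $f$ lies in the closure of an open set in which maps with a homoclinic tangency to the continuation of $P$ are dense.*

**Turaev's theorem** ([T, Theorem 1 and the statement following it]). *Let $1\le\ell<\infty$ and $\delta>0$. Let $D\subset\mathbb R^n$ be a ball and $G:\mathbb B\to\mathbb R^n$ an orientation-preserving $C^\ell$ embedding. There are $C^\ell$ diffeomorphisms $g,\psi$ of $\mathbb R^n$ and $N\ge1$ such that $g=\mathrm{id}$ outside $D$, $\psi(\mathbb B)\subset D$, and*
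$$\|g-\mathrm{id}\|_{C^\ell}<\delta,\qquad\|\psi^{-1}g^N\psi-G\|_{C^\ell(\mathbb B)}<\delta.$$

The main task is therefore to create a periodic point whose return map has the $\ell$-jet of the identity. We use complex multipliers to permute eigendirections, an idea from [BDP]. We compose shears, as in [A, T], and cancel jets along many connecting orbits, in the spirit of [AST].

Rescaling near a tangency only produces limits with constant Jacobian, which cannot control the whole jet. The main new step is to keep the logarithm of the Jacobian as a separate variable, magnified at its own rate. The limit then lies in a semidirect product that has the same dimension as the full jet group, and quadratic tangencies suffice to control it.

## 2. Perturbations along connections

Fix $\ell=r$ if $r$ is finite, and an arbitrary integer $\ell\ge2$ if $r=\infty$. "Small" means $C^\ell$-small. Let $\mathcal J$ be the Lie group of $\ell$-jets at $0$ of local diffeomorphisms of $(\mathbb R^n,0)$.

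### Connections and sites

At a saddle $P$ we use a chart $z=(x,y)\in\mathbb R^s\times\mathbb R^{n-s}$ with $W^s_{loc}=\{y=0\}$ and $W^u_{loc}=\{x=0\}$. The *local map* is the first-return map near $P$.

A *connection* from $P$ to $Q$ is a nonperiodic orbit that tends to the orbit of $P$ in the past and to the orbit of $Q$ in the future. Choose points $a\in W^u_{loc}(P)$ and $b=f^N(a)\in W^s_{loc}(Q)$ on it, with $N\ge2$. Its *transition* is the map $T=f^N$ near $a$, written in the charts. Translating $a$ and $b$ to the origin, we also regard $T$ as an element of $\mathcal J$.

At each stage we keep track of finitely many saddle orbits and connections between them. Their union $X$ is compact, and each point of a connection is isolated in $X$. A *site* of a connection is a small ball centred at some $f^i(a)$, $0<i<N$, whose closure meets $X$ only at the centre.

**(P)** *Any map $T'$ close to $T$ is, on a fixed smaller neighbourhood of $a$, the transition of a map $f'$ close to $f$. The map $f'$ equals $f$ outside the site and depends continuously on $T'$.*

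Indeed, take $f'=f\circ h$, where $h$ is a cut-off of $f^iT^{-1}T'f^{-i}$. This does not change $f$ near the other orbits in $X$.

Local invariant manifolds depend $C^1$-continuously on the map. So if a small perturbation splits a tangency, a further small perturbation at its site restores it; one can take $h$ affine near the centre. We do this without further comment. In particular, we may assume that $f$ is $C^\infty$: approximate it by a smooth map with the same 1-jets along the chosen periodic orbits, and restore the tangency.

We also use the following standard facts.

**(H)** If a class contains more than one orbit, there are infinitely many transverse connections from any of its saddles to any other, and to itself. The union $\Lambda$ of a saddle orbit $P$ and a transverse homoclinic connection is hyperbolic. For all maps close to $f$ and all large $k_1,\dots,k_m$, there is a periodic orbit near $\Lambda$ that follows the connection $m$ times, with $k_i$ iterations of the local map in between. All periodic orbits near $\Lambda$ belong to the class of $P$. Stable spaces of orbits near $\Lambda$ depend continuously on the point and on the map.

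### Closing a chain of connections

Call a saddle *generic* if its multipliers are simple and, taking one from each conjugate pair:

- the logarithms of their moduli are rationally independent;
- the arguments of the nonreal ones, together with $\pi$, are rationally independent.

A small perturbation makes a saddle generic. By Sternberg's theorem, the local map is then a linear map $L$ in a $C^\infty$ chart. We take $L$ block diagonal with strictly increasing moduli, each block being a real number or a multiple of a plane rotation $R_\theta$.

After a perturbation at sites, the local map is still linear in a smaller chart. Moving $a$ and $b$ into smaller charts only multiplies $T$ on both sides by powers of the local maps.

**Lemma 4.** *Let $P_0,\dots,P_m$ be generic saddles, not necessarily distinct, with local maps $L_i$. Let $T_i$ be the transitions of distinct connections from $P_{i-1}$ to $P_i$. Take sequences $k_i\to\infty$ and $T_i'\to T_i$ in $\mathcal J$. Perturbations at the sites, tending to zero, produce either of the following, as we choose:*

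1. *a connection from $P_0$ to $P_m$ with transition jet $T_m'L_{m-1}^{k_{m-1}}\cdots L_1^{k_1}T_1'$;*
2. *if $P_0=P_m$, a periodic point with first-return jet $L_m^{k_m}T_m'\cdots L_1^{k_1}T_1'$.*

*Proof.* In the chart at $P_i$ write $b_i=(x,0)$ and $a_{i+1}=(0,y)$. Let $L_i^s,L_i^u$ be the stable and unstable parts of $L_i$, and put
$$b_i'=(x,(L_i^u)^{-k_i}y),\qquad a_{i+1}'=((L_i^s)^{k_i}x,y).$$
Then $L_i^{k_i}b_i'=a_{i+1}'$, $b_i'\to b_i$ and $a_{i+1}'\to a_{i+1}$. In case 1 put $a_1'=a_1$ and $b_m'=b_m$. In case 2 read indices cyclically.

The orbit segment from $b_i'$ to $a_{i+1}'$ accumulates only on the forward orbit of $b_i$, the orbit of $P_i$ and the backward orbit of $a_{i+1}$. Hence it eventually avoids all sites.

Add to $T_i$ a polynomial of degree at most $\ell$, tending to zero, so that it sends $a_i'$ to $b_i'$ with jet $T_i'$. Now apply (P). In case 2 the orbit enters the first site exactly once, so the displayed jet is that of its first return. ∎

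**Lemma 5.** *In case 2, suppose $DT_i=U_iW_iV_i$. Here $U_i$ is block upper unitriangular for the blocks of $L_i$, and $V_i$ is block lower unitriangular for the blocks of $L_{i-1}$. Write*
$$U_i^{-1}T_iV_i^{-1}=N_iW_i,\qquad DN_i(0)=I. \tag{1}$$
*For any $k_i\to\infty$ and any matrices $Z_i\to I$, perturbations tending to zero produce a first-return jet linearly conjugate to*
$$(L_m^{k_m}Z_mN_mW_m)\cdots(L_1^{k_1}Z_1N_1W_1). \tag{2}$$

*Proof.* Since the moduli increase along the diagonal,
$$\hat U_i=L_i^{k_i}U_i^{-1}L_i^{-k_i}\to I,\qquad \hat V_i=L_i^{-k_i}V_{i+1}^{-1}L_i^{k_i}\to I.$$
Apply Lemma 4 with $T_i'=U_i\hat V_iZ_iN_iW_iV_i\hat U_{i-1}$. Then use the identity $V_{i+1}\hat U_iL_i^{k_i}U_i\hat V_i=L_i^{k_i}$. ∎

## 3. A supply of connections

In Sections 3–5 we prove the following.

**Proposition 6.** *Under (T), (F) and (V), an arbitrarily small perturbation of $f$ has a periodic spot.*

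The statement is symmetric under $f\mapsto f^{-1}$. Since $n\ge3$, we may assume $s\ge2$. First make generic the saddle in (T), the saddles $Q_j$ in (F), and the two saddles in (V).

**Lemma 7.** *After a small perturbation, the class also contains generic saddles $P_+$ and $P_-$ with real multipliers such that*
$$\log J(P_+)>0>\log J(P_-),\qquad \log J(P_+)/\log J(P_-)\notin\mathbb Q.$$

*Proof.* Take either saddle $P$ from (V), with local map $L$ and a transverse homoclinic connection. By (P) we may assume that $DT=UWV$ as in Lemma 5, with $W$ block diagonal, and that no $2\times2$ block of $W$ is a similarity. Lemma 5 with $m=1$ gives periodic points whose derivative is conjugate to $L^kW$. They belong to the class by (H).

Write a $2\times2$ block of $W$ as $E\Sigma$, with $E$ orthogonal and $\Sigma$ positive symmetric with distinct eigenvalues. There is a rotation $R$ such that $RE$ is the identity or a reflection commuting with $\Sigma$. Then $RE\Sigma$ has real eigenvalues of distinct moduli.

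By Kronecker's theorem we can choose $k\to\infty$ so that the rotations in $L^k$ converge to these rotations $R$, in all blocks at once. For large such $k$, the eigenvalues of $L^kW$ are real with distinct moduli. Also $J(P)^k|\det W|$ is on the same side of 1 as $J(P)$. A last perturbation near the two new orbits gives the arithmetic conditions. ∎

For a matrix $A$, let $\Delta_j(A)$ be the minor with rows and columns $j+1,\dots,n$. It is unchanged by $A\mapsto UAV$ with $U$ upper and $V$ lower unitriangular. A connection is nontransverse exactly when $\Delta_s(DT)=0$.

A connection between the saddles $P_\pm$ has *type $j$* if $DT=UWV$ with such $U,V$ and a monomial matrix $W$. The permutation of $W$ must be the transposition $(j\ \,j{+}1)$ if $1\le j\le n-1$, and the identity if $j=0$. For type $s$ we also require that the jet $N=(N^1,\dots,N^n)$ in (1) satisfy
$$\partial_{z_s}^2N^{s+1}(0)\ne0,\qquad \partial_{z_s}\log\det DN(0)\ne0. \tag{3}$$

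**Lemma 8.** *Small perturbations, which do not change $f$ near the chosen periodic orbits, produce simultaneously any prescribed finite numbers of distinct connections of the following kinds:*

- *type $0$ from $P_+$ to $P_-$, and from $P_-$ to $P_+$;*
- *type $j$ from $P_+$ to itself, for each $1\le j\le n-1$.*

*Proof.* We create the connections one at a time. We keep the earlier ones in $X$, and take new transverse connections from (H) whenever needed. A generic matrix has type 0, so (P) gives the first kind.

**Step 1: for type $j$ it suffices to have $\Delta_j(A)=0$, where $A=DT$.** The corresponding corner block has a kernel vector $v=(v_{j+1},\dots,v_n)$. Multiplying this block on the right by a matrix near $I$, we may assume $v_{j+1}\ne0$.

Consider the linear space of matrices whose corner block kills $v$. It contains $W_0V_0$, where $W_0$ is the permutation matrix of $(j\ \,j{+}1)$ and $V_0$ is lower unitriangular with $V_0(0,v)=v_{j+1}e_{j+1}$. We have $\Delta_i(W_0V_0)=\pm1$ for $i\ne j$. So a small change of $A$ in this space makes all $\Delta_i(A)$ with $i\ne j$ nonzero.

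Gaussian elimination now reduces $A$ to a matrix that is diagonal except for one block at positions $j,j+1$, of the form
$$\begin{pmatrix}\alpha&\beta\\ \gamma&0\end{pmatrix}=\begin{pmatrix}1&\alpha/\gamma\\0&1\end{pmatrix}\begin{pmatrix}0&\beta\\ \gamma&0\end{pmatrix}.$$
This gives the required factorization. For $j=s$, a small change of the second derivatives gives (3).

**Step 2: $j\ne s$.** Take transverse connections $P_+\to Q_j\to P_+$, with derivatives $A_1,A_2$. By (P) we may assume $\Delta_j(A_1)\Delta_j(A_2)\ne0$. Let $L$ be the local map of $Q_j$. Let $R_\phi$ be the rotation in the plane of $e_j,e_{j+1}$, and $\theta$ the rotation angle of $L$ in that plane.

The dominant invariant subspace of $\bigwedge^{n-j}L$ is $\mathrm{span}(e_j,e_{j+1})\wedge e_{j+2}\wedge\dots\wedge e_n$. On it, $L$ acts as $\kappa R_\theta$ with $\kappa$ real. Hence, uniformly in $\phi$,
$$\kappa^{-k}\Delta_j(A_2L^kR_\phi A_1)=c\cos(k\theta+\phi+\phi_*)+o(1),\qquad c\ne0.$$
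Choose $k\to\infty$ with $k\theta+\phi_*\to\pi/2$ modulo $2\pi$. By the intermediate value theorem the minor vanishes at some $\phi_k\to0$. Apply Lemma 4(1).

**Step 3: moving a tangency.** Let $P$ be a generic saddle of the class with a tangency, with derivative $A_2$. Let $P'$ be another generic saddle of the class. Take transverse connections $P'\to P$ and $P\to P'$, with derivatives $A_1$ and $A_3$.

Let $E^s,E^u$ be the coordinate subspaces and $L$ the local map of $P$. Then $L^kA_1E^u\to E^u$ and $L^{-k}A_3^{-1}E^s\to E^s$. Since $A_2E^u\cap E^s\ne0$, there are $A_2'\to A_2$ with
$$A_3L^kA_2'L^kA_1E^u\cap E^s\ne0.$$
Lemma 4(1) thus replaces the tangency of $P$ by a tangency of $P'$.

**Step 4: $j=s$.** By Step 3 it is enough to show that a tangency $\Gamma$ of $Q=Q_{s-1}$ produces a further tangency while $\Gamma$ and the other tracked connections are retained.

Let $T$ be the transition of $\Gamma$, and let $S$ be a small closed disc around $a$ in $T^{-1}(W^s_{loc})$. The projection $S\to\mathbb R^s$, $(x,y)\mapsto x$, is singular at $a$. A small change of the 2-jet of $T$ makes it a fold, that is, equivalent to $(w,t)\mapsto(w,t^2)$. Shrinking $S$, we may assume that $a$ is its only zero. Near $0$, its image is a region $\{\rho\ge0\}$ with $\rho(0)=0$ and $d\rho(0)\neq0$, and it has a continuous right inverse $x\mapsto(x,\eta(x))$ on this region. We may also assume that $d\rho(0)$ does not vanish on the plane of $e_{s-1},e_s$, where $L$ acts as $\lambda R_\theta$.

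Take a new transverse homoclinic connection of $Q$. Near its point $b$, the unstable manifold is a graph $x=h(y)$. By (P) we may assume that $h(0)$ has a nonzero component $\hat x$ in the same plane. Use (P) again to compose its transition with the rotation $R_\phi$ of the chart in that plane, for $|\phi|\le\phi_0$, where $\phi_0$ is arbitrarily small. For large $k$, the zeros of
$$F_{k,\phi}:S\to\mathbb R^s,\qquad F_{k,\phi}(x,y)=x-(L^s)^kR_\phi h((L^u)^{-k}y)$$
are homoclinic points. Degenerate zeros are tangencies. There are no zeros on $\partial S$.

Choose $k\to\infty$ with $k\theta\to\theta_*$ modulo $2\pi$, where $d\rho(0)R_{\theta_*}\hat x=0$. Uniformly on $S$,
$$(L^s)^kR_\phi h((L^u)^{-k}y)=\lambda^k\big(R_{\theta_*+\phi}\hat x+o(1)\big).$$
At one of the values $\phi=\pm\phi_0$ this point lies in $\{\rho<0\}$, so there is no zero.

At the other value, fix a small $\epsilon>0$. The closed ball with centre $\lambda^kR_{\theta_*+\phi}\hat x$ and radius $\epsilon\lambda^k$ lies in $\{\rho>0\}$. It is mapped into itself by $x\mapsto(L^s)^kR_\phi h((L^u)^{-k}\eta(x))$. Brouwer's theorem gives a zero.

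The number of zeros therefore changes with $\phi$, so some zero is degenerate. The resulting tangency passes through the new site, and hence differs from all the retained connections. ∎

Much stronger results on multiplying tangencies are proved in [MT, Theorem 1].

## 4. An algebraic lemma

Let $\mathcal P$ be the space of $(\ell-1)$-jets at $0$ of real functions vanishing at $0$. For $F\in\mathcal J$ put
$$\mathcal L(F)=\log\frac{\det DF}{\det DF(0)}\in\mathcal P.$$
Then $\mathcal L(FG)=\mathcal L(F)\circ G+\mathcal L(G)$. In particular $\mathcal J_0=\{F:\mathcal L(F)=0\}$ is a closed subgroup.

Make $\mathcal J\times\mathcal P$ a Lie group by
$$(F,\varphi)(G,\psi)=(FG,\ \varphi\circ G+\psi),$$
and let $\mathcal G$ be the subgroup $\mathcal J_0\times\mathcal P$. We identify $g\in GL_n=GL_n(\mathbb R)$ with $(g,0)$. Put
$$\sigma_{d,c}=(z+d\,z_s^2e_{s+1},\ c\,z_s)\in\mathcal G,\qquad\sigma=\sigma_{1,1}.$$
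The elements $\sigma_{d,c}$ form a group isomorphic to $\mathbb R^2$. For $D=\mathrm{diag}(t_1,\dots,t_n)$ we have $D^{-1}\sigma D=\sigma_{t_s^2/t_{s+1},\,t_s}$. Since $n\ge3$, a third diagonal entry can be used to fix the determinant. Hence:

$$\text{if }cd\ne0,\text{ then }\sigma_{d,c}\text{ is conjugate to }\sigma\text{ by an element of }SL_n. \tag{4}$$

**Lemma 9.** *There are $p\ge1$ and $h=(h_0,\dots,h_p)\in SL_n^{p+1}$ such that the map*
$$\Psi:GL_n^{p+1}\to\mathcal G,\qquad\Psi(g_0,\dots,g_p)=g_p\,\sigma\,g_{p-1}\cdots\sigma\,g_0,$$
*satisfies $\Psi(h)=1$ and is a submersion at $h$. If this holds for $p$, it also holds for $2p$.*

*Proof.* Let $\mathcal H$ be the semigroup generated by $SL_n$ and $\sigma$. By (4) it contains $\sigma^{-1}=\sigma_{-1,-1}$, so it is a group. It contains every $\sigma_{d,c}$, since each is a product of two elements as in (4).

The Lie algebra of $\mathcal G$ is
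$$\mathfrak g=\mathfrak{gl}_n\oplus\bigoplus_{k=2}^{\ell}\mathfrak s_k\oplus\bigoplus_{k=1}^{\ell-1}\mathcal P_k.$$
Here $\mathfrak s_k$ consists of the divergence-free homogeneous polynomial vector fields of degree $k$, and $\mathcal P_k$ of the homogeneous polynomials of degree $k$. Up to a sign convention, the bracket of a vector field with a function is the derivative of the function along the field.

The spaces $\mathcal P_k$ and $\mathfrak s_k$ are irreducible $\mathfrak{sl}_n$-modules. For $\mathfrak s_k$ this follows from Pieri's rule [FH, §15.3]: $\mathcal P_k\otimes\mathbb R^n$ has exactly two irreducible summands, and the divergence maps it onto $\mathcal P_{k-1}$.

Let $\mathfrak h$ be the Lie algebra generated by $\mathfrak{sl}_n$, $Y=z_s^2\partial_{s+1}$ and $z_s\in\mathcal P_1$. By irreducibility it contains $\mathfrak s_2$ and $\mathcal P_1$. For an index $t\notin\{s,s+1\}$,
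$$[Y,z_{s+1}^k\partial_t]=\pm k\,z_s^2z_{s+1}^{k-1}\partial_t,\qquad[Y,z_{s+1}^k]=\pm k\,z_s^2z_{s+1}^{k-1}.$$
By induction and irreducibility, $\mathfrak h$ contains all the $\mathfrak s_k$ and $\mathcal P_k$.

The subspace $\mathfrak w=\sum_{\eta\in\mathcal H}\mathrm{Ad}(\eta)\mathfrak{gl}_n$ is invariant under $\mathrm{Ad}\,\mathcal H$, and hence under $\mathrm{ad}\,\mathfrak h$. It contains the Euler field $\sum z_i\partial_i$. Bracketing with the Euler field multiplies each $\mathfrak s_k$ and each $\mathcal P_k$ by a nonzero scalar. Therefore $\mathfrak w=\mathfrak g$.

Choose finitely many $\eta_i\in\mathcal H$ with $\sum_i\mathrm{Ad}(\eta_i)\mathfrak{gl}_n=\mathfrak g$. The map $(\gamma_i)\mapsto\prod_i\eta_i\gamma_i\eta_i^{-1}$, with $\gamma_i\in GL_n$, sends $(I,\dots,I)$ to $1$ and is a submersion there. Write each $\eta_i^{\pm1}$ as a word in $\sigma$ and elements of $SL_n$. This factors the map through some $\Psi$, with $(I,\dots,I)$ sent to a point $h\in SL_n^{p+1}$. The first claim follows.

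For the last claim, concatenate the word $\Psi(h)$ with itself. ∎

## 5. Proof of Proposition 6

We first prescribe how the logarithms of the side lengths of a small box change along the periodic orbit. We then build an orbit that follows this prescription.

### 5.1. A closed route

Let $\chi^\pm_i=\log|\mu_i(P_\pm)|$. A *state* is a pair $(\pm,w)$, with $w$ a permutation of $\{1,\dots,n\}$. Its *velocity* is
$$v(\pm,w)=(\chi^\pm_{w(1)},\dots,\chi^\pm_{w(n)})\in\mathbb R^n.$$
A *move of type $0$* changes the sign and keeps $w$. A *move of type $j\ge1$* takes $(+,w)$ to $(+,(j\ \,j{+}1)\circ w)$. Any state can be reached from any other by moves.

A *route* is a polygonal path in $\mathbb R^n$ with a state attached to each leg. The displacement along a leg is a positive multiple of its velocity, and consecutive states differ by a move. Let $\mathcal C=(-1,1)^n$.

**Lemma 10.** *Any two points of $\mathcal C$ are joined by a route in $\mathcal C$ with prescribed first and last states.*

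*Proof.* Fix a sequence of moves from the first state to the last that visits all states. Let $v_i$ be the successive velocities.

Differences of permutations of $\chi^+$ span the hyperplane of vectors with zero coordinate sum. Moreover,
$$\sum_wv(\pm,w)=(n-1)!\,\log J(P_\pm)\,(1,\dots,1),$$
and the two logarithms have opposite signs. So the $v_i$ span $\mathbb R^n$ and satisfy a linear relation with all coefficients positive.

It follows that for every $\epsilon>0$ the set $\{\sum\tau_iv_i:0<\tau_i<\epsilon\}$ is a neighbourhood of $0$. Thus sufficiently close points are joined by short routes with any prescribed first and last states. Subdivide the segment between the given points and concatenate such routes, merging adjacent legs with the same state. ∎

An *apex* is a corner at $e_s-e_{s+1}$ where a move of type $s$ leads from the state $(+,(s\ \,s{+}1))$ to $(+,\mathrm{id})$. Since $\chi_s^+<0<\chi_{s+1}^+$, both adjacent legs lie in $\mathcal C$ near the apex, apart from the apex itself.

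Call a corner at $\xi\in\mathcal C$:

- *round* if $\xi=0$;
- *upper* if the coordinates of $\xi$ strictly increase;
- *lower* if they strictly decrease.

By Gaussian elimination there is $q$ such that every element of $SL_n$ is a product of $2q$ alternately upper and lower unitriangular matrices, starting with either kind. Take $p$ from Lemma 9. By Lemma 10 there is a closed route with corners $\xi_1,\dots,\xi_m$,
$$\xi_{i+1}=\xi_i+\tau_iv_i,\qquad\tau_i>0,\qquad\xi_1=\xi_{m+1}=0,$$
that has the following properties.

1. The last leg has state $(+,\mathrm{id})$, and the move at the first corner starts from this state.
2. There are exactly $p$ apexes, and all other corners lie in $\mathcal C$.
3. The apexes cut the route into stretches numbered $0,\dots,p$. In each stretch we mark a round corner and then $2q$ later corners, alternately upper and lower.

### 5.2. The corresponding product

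By Lemma 8, assign distinct connections to the corners, with the types of the corresponding moves. Let $W_i,N_i$ be as in (1). Let $L_i$ be the local map of $P_+$ or $P_-$, according to the sign of the state of leg $i$.

We may assume that $\det(W_m\cdots W_1)>0$. Indeed, take enough connections for two copies of the route. If neither copy gives a positive determinant, concatenate them. The doubled route satisfies 1–3 with $2p$ in place of $p$, which Lemma 9 allows.

For a large integer $K$, choose even integers $k_i$ with $k_i-K\tau_i$ bounded. Pass to a subsequence of $K$ along which these differences converge. For $\xi\in\mathbb R^n$, write $e^{\xi}$ for the diagonal matrix whose entries are the exponentials of the coordinates of $\xi$. Put
$$G_i=W_iL_{i-1}^{k_{i-1}}W_{i-1}\cdots L_1^{k_1}W_1,\qquad G=L_m^{k_m}G_m.$$
The permutation of the monomial matrix $G_i$ is the permutation in the state of leg $i$. Since $k_i$ is even, $L_i^{k_i}G_i=G_ie^{k_iv_i}$. Consequently
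$$G_i=C_i(K)\,e^{K\xi_i},\qquad G\to G_\infty, \tag{5}$$
where the matrices $C_i(K)$ converge in $GL_n$ and $\det G_\infty>0$. At an apex, $C_i(K)$ is diagonal.

We may also assume that $\det G_\infty=1$. Adding fixed even integers to two of the $k_i$ changes $\log\det G_\infty$ by any prescribed element of the dense group
$$2\mathbb Z\log J(P_+)+2\mathbb Z\log J(P_-).$$
So we can make $\det G_\infty$ arbitrarily close to 1. We then use (P) to precompose the jet $T_1$ with a homothety close to the identity. This rescales $W_1$ and leaves $N_1$ unchanged.

Take $Z_i=G_iY_iG_i^{-1}$, with $Y_i$ as follows.

- At the marked round corner of stretch $j$, $Y_i=\gamma_j$ is a variable matrix near $I$.
- At a marked upper or lower corner, $Y_i$ is a fixed upper or lower unitriangular matrix, respectively.
- At all other corners, $Y_i=I$.

By (5), $Z_i\to I$ at upper and lower corners, whichever fixed matrices we use. At round corners, $Z_i\to I$ provided $\gamma_j\to I$. The product $H_j$ of the unitriangular matrices in stretch $j$ can be any element of $SL_n$.

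With $\gamma=(\gamma_0,\dots,\gamma_p)$, the jet (2) equals
$$F_K(\gamma)=G\cdot Y_m(G_m^{-1}N_mG_m)\cdots Y_1(G_1^{-1}N_1G_1). \tag{6}$$

### 5.3. Rescaling the map and its Jacobian

For $F\in\mathcal J$ define
$$F^{[K]}(z)=e^{3K}F(e^{-3K}z),\qquad\Theta_K(F)=\big(F^{[K]},\ e^{2K}\mathcal L(F^{[K]})\big).$$
Then $\Theta_K:\mathcal J\to\mathcal J\times\mathcal P$ is a group homomorphism, and $\Theta_K(g)=g$ for linear $g$.

**Lemma 11.** *As $K\to\infty$, $\Theta_K(G_i^{-1}N_iG_i)$ tends to $1$ if corner $i$ is not an apex. At an apex it tends to some $\sigma_{d,c}$ with $cd\ne0$.*

*Proof.* The jets $\tilde N=C_i(K)^{-1}N_iC_i(K)$ converge and are tangent to the identity. Put $\xi=\xi_i\in[-1,1]^n$.

To obtain the first component of $\Theta_K(G_i^{-1}N_iG_i)$, multiply the coefficient of $z^\alpha e_t$ in $\tilde N$, $|\alpha|\ge2$, by $e^{KE}$, where
$$E=\langle\alpha,\xi\rangle-\langle e_t,\xi\rangle-3(|\alpha|-1)\le4-2|\alpha|\le0.$$
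We have $E=0$ exactly when the corner is an apex, $z^\alpha=z_s^2$ and $t=s+1$.

To obtain the second component, multiply the coefficient of $z^\alpha$ in $\mathcal L(\tilde N)$, $|\alpha|\ge1$, by $e^{KE'}$, where
$$E'=2+\langle\alpha,\xi\rangle-3|\alpha|\le2-2|\alpha|\le0.$$
We have $E'=0$ exactly when the corner is an apex and $z^\alpha=z_s$.

At an apex, $C_i(K)$ is diagonal, so the two surviving coefficients have nonzero limits by (3). ∎

By (4), the limit at the $j$-th apex is $D_j\sigma D_j^{-1}$ with $D_j\in SL_n$. Put $D_0=I$ and $D_{p+1}=G_\infty^{-1}$. Choose the unitriangular matrices so that $H_j=D_{j+1}h_jD_j^{-1}$, with $h$ from Lemma 9. Then (6) and Lemma 11 give, uniformly for $\gamma$ near $\mathbf I=(I,\dots,I)$,
$$\Theta_K(F_K(\gamma))\longrightarrow\Phi(\gamma):=\Psi\big(h_0D_0^{-1}\gamma_0D_0,\ \dots,\ h_pD_p^{-1}\gamma_pD_p\big).$$
By Lemma 9, $\Phi(\mathbf I)=1$, and $\Phi$ is a submersion into $\mathcal G$ at $\mathbf I$.

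### 5.4. An exact solution

Let $\Pi$ be a smooth retraction of a neighbourhood of the identity in $\mathcal J$ onto its intersection with $\mathcal J_0$. Restrict $\gamma$ to a small disc through $\mathbf I$ that $\Phi$ maps diffeomorphically onto a neighbourhood of $1$ in $\mathcal G$.

On this disc, the continuous $\mathcal G$-valued maps $(\Pi\times\mathrm{id})\circ\Theta_K\circ F_K$ converge uniformly to $\Phi$. By Brouwer degree, for large $K$ they take the value $1$ at points $\gamma_K\to\mathbf I$. For $F=F_K(\gamma_K)$ this means
$$\Pi(F^{[K]})=\mathrm{id},\qquad\mathcal L(F^{[K]})=0.$$
The second equation says that $F^{[K]}\in\mathcal J_0$. The first then gives $F^{[K]}=\mathrm{id}$. Thus $F_K(\gamma_K)=\mathrm{id}$ exactly.

For these parameters all $Z_i$ tend to $I$. By Lemma 5, an arbitrarily small $C^\infty$ perturbation $f'$ of $f$ has a periodic point with first-return map
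$$R(z)=z+O(|z|^{\ell+1}).$$
Let $\beta$ be a bump function equal to 1 near $0$, and put
$$u_\epsilon(z)=z+\beta(z/\epsilon)\,(R^{-1}(z)-z).$$
Then $\|u_\epsilon-\mathrm{id}\|_{C^\ell}=O(\epsilon)$, and $f'\circ u_\epsilon$ has a periodic spot for small $\epsilon$. When $r=\infty$ the integer $\ell$ was arbitrary, so Proposition 6 holds for every $r$. ∎

## 6. Proofs of Theorem 2 and Corollary 3

**Genericity.** Conditions (F) and (V), and the homoclinic relations involved, are open. By the Newhouse theorem, $f$ lies in the closure of an open set $\mathcal N$ in which maps satisfying (T), (F) and (V) are dense. By Proposition 6, maps with a periodic spot are dense in $\mathcal N$.

Let $\mathcal V$ be a nonempty open set of orientation-preserving embeddings. Let $\mathcal N(\mathcal V,m)$ be the set of maps in $\mathcal N$ that have $m$ renormalized iterates in $\mathcal V$ with disjoint tracks. This set is open.

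It is also dense. Given a map with a periodic spot, choose $m$ disjoint balls inside the spot. Precompose the map with the $m$ near-identity maps that Turaev's theorem provides for these balls. The orbits of the balls remain disjoint. If $r=\infty$, apply the theorem with large $\ell$ and smooth $g$ and $\psi$.

Intersecting the sets $\mathcal N(\mathcal V,m)$ over all $m$ and over a countable base of sets $\mathcal V$ gives a residual set of universal maps. Note that this argument applies to any open set in which periodic spots are dense.

**Existence.** Choose finitely many orientation-preserving, block-conformal, hyperbolic linear maps $L_i$ with stable dimension $s$ whose spectra meet (F) and (V). In a chart of $M$, let $f$ act as $L_i$ on small, well-separated round balls $B_i$, fixing their centres.

Choose distinct exit points on the unstable spaces, in $\mathrm{int}f(B_i)\setminus B_i$. Choose distinct entry points on the stable spaces, in $\mathrm{int}B_j\setminus f(B_j)$. Map tiny balls around the exit points to neighbourhoods of the entry points by orientation-preserving affine maps. Do this so as to obtain a transverse connection for every ordered pair $(i,j)$, and one nontransverse homoclinic connection.

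The domains are disjoint closed balls, and their images are disjoint closed ellipsoids. By the disc theorem, $f$ extends to a diffeomorphism supported in the chart. It satisfies (T), (F) and (V). This proves Theorem 2. ∎

**Proof of Corollary 3.** An attractor of a renormalized iterate, with trapping region in $\mathbb B$, gives an attractor of $f^N$ whose $f$-orbit lies in the track. Disjoint tracks give distinct attractors, which proves item 1.

For item 2, write points of $\mathbb R^n$ as $(X,X',X'')$ with $X,X'\in\mathbb R^p$. The maps
$$(X,X',X'')\mapsto(\Phi(X)+\epsilon X',\,-\epsilon X,\,\epsilon X''),\qquad\epsilon>0,$$
are orientation-preserving embeddings. They converge to $(\Phi(X),0,0)$ as $\epsilon\to0$. ∎

## 7. Proof of Theorem 1

It suffices to approximate $f$ by maps satisfying (T), (F) and (V), and then take the union of the open sets given by Theorem 2. As in Section 2, we may assume that $f$ is smooth. Let $F$ be the local map at $O$. It is not assumed linear in Steps 1 and 2.

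**Step 1: a tangency and a transverse connection coexist, with the multipliers of $O$ unchanged.**

Use (P) to make the tangency quadratic. Unfold it by transitions $T_\nu$, $0\le\nu\le\nu_0$, so that transverse homoclinic points appear near $a$ for $\nu>0$. Choose a small compact neighbourhood $V$ of $a$, and then $\nu_0$ arbitrarily small, so that
$$V\cap W^u_{loc}\cap T_\nu^{-1}(W^s_{loc})\subset\mathrm{int}\,V\qquad(0\le\nu\le\nu_0). \tag{7}$$

Let $\mathcal Y_k$ be the compact set of pairs $(z,\nu)$ such that:

- $z\in V\cap W^u_{loc}$;
- $T_\nu z$ stays in a fixed closed chart box for $k$ iterations of $F$;
- $z'=F^kT_\nu z$ lies in $V$, and $T_\nu z'\in W^s_{loc}$.

As $k\to\infty$, both $z$ and $z'$ accumulate only on the sets in (7). So for large $k$ they lie in $\mathrm{int}\,V$, and the passage between them avoids the site and the boundary of the box. By the inclination lemma, $\mathcal Y_k$ contains a pair with $\nu=\nu_0$ when $k$ is large. Fix such a $k$, and take a pair in $\mathcal Y_k$ with the least value $\nu_*$.

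If $\nu_*>0$, the corresponding homoclinic orbit is nontransverse, since otherwise it would persist for smaller $\nu$. It coexists with the transverse orbits born in the unfolding.

If $\nu_*=0$, we have a homoclinic orbit different from the original tangency, since it visits the site twice. Make it transverse by (P), at a site of its own.

**Step 2: condition (V).**

From now on $T,a,b$ refer to the transverse connection. Since $J(O)=1$, the series in
$$\kappa=\log|\det DT(a)|+\sum_{i\ge0}\log|\det DF(F^ib)|+\sum_{i\ge1}\log|\det DF(F^{-i}a)|$$
converge. By (P) we may assume $\kappa\ne0$.

Take $f_k\to f$ with the same stable multipliers at $O$ and with $\log J(O)=-\kappa/(2k)$. By (H), $f_k$ has a saddle $O_k$ in the class of $O$ that follows the connection once and makes $k$ iterations of the local map. After $i$ of these iterations its distance from $O$ is at most $C(\vartheta^i+\vartheta^{k-i})$, with uniform constants $C$ and $\vartheta<1$. Dominated convergence gives
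$$\log J(O_k)=k\log J(O)+\kappa+o(1)=\kappa/2+o(1).$$
So $J(O)$ and $J(O_k)$ lie on opposite sides of 1 for large $k$.

Restore the tangency at its site, which is disjoint from a neighbourhood of the hyperbolic set used in (H). Now (T) and (V) hold, and still $|\mu_1|=|\mu_2|$.

**Step 3: condition (F).**

We need a saddle in the class with nonreal stable multipliers. If $\mu_1,\mu_2$ are nonreal, $O$ is such a saddle. If $\mu_1=\mu_2$, a small perturbation of the derivative at $O$ makes them nonreal.

There remains the resonant case of [GO], with multipliers $\lambda,-\lambda,\gamma$ and $\lambda>0$. Perturb $\gamma$ so that $\log|\gamma|/\log\lambda$ is irrational. Then there is no relation $\mu_i=\mu^\alpha$ with $|\alpha|\ge2$. By Sternberg's theorem, the local map is $\mathrm{diag}(\lambda,-\lambda,\gamma)$ in a smooth chart.

The stable planes at $a$ and $b$ project isomorphically onto the $x$-plane. In these coordinates, $DT$ acts between them by an invertible $2\times2$ matrix $B$. By (P), we may assume that all entries of $B$ are nonzero and that $|B_{11}|\ne|B_{22}|$. Choose $\varepsilon=\pm1$ and $t_*\ne0$ with $e^{2t_*}=-\varepsilon B_{22}/B_{11}$, and put
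$$B(t)=B\,\mathrm{diag}(e^t,\varepsilon e^{-t}),\qquad C=B(t_*).$$
Then $\mathrm{tr}\,C=0$, so $C^{-1}$ is a scalar multiple of $C$.

Let $H=\mathrm{diag}(1,-1)$ and $H'=CHC^{-1}$. Both off-diagonal entries of $H'$ are nonzero, so $H$ and $H'$ generate $\mathfrak{sl}_2$. Hence every element of $SL_2(\mathbb R)$ is a product of matrices $e^{\alpha H'}e^{\beta H}$ with $|\alpha|,|\beta|<|t_*|$. Each such matrix is a scalar multiple of $B(t_*+\alpha)B(t_*+\beta)$. Therefore there are $t_1,\dots,t_m$, all of the sign of $t_*$, such that $B(t_m)\cdots B(t_1)$ has nonreal eigenvalues.

Take $f_N\to f$ whose local map is
$$\mathrm{diag}(\lambda e^{t_*/N},-\lambda e^{-t_*/N},\gamma)$$
on a fixed chart box containing $a$ and $b$. Choose integers $k_i=Nt_i/t_*+O(1)$ with $(-1)^{k_i}=\varepsilon$, and take the periodic orbit of $f_N$ given by (H).

On the $x$-projections of its stable planes, the $i$-th local passage acts by
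$$\lambda^{k_i}\big(\mathrm{diag}(e^{t_i},\varepsilon e^{-t_i})+o(1)\big).$$
By continuity of the stable spaces, each transition acts by $B+o(1)$. So, after division by a scalar, the stable part of the return derivative converges to $B(t_m)\cdots B(t_1)$.

For large $N$, this saddle has nonreal stable multipliers and belongs to the class of $O$. Condition (V) persists, and we restore the tangency as before. Thus (T), (F) and (V) hold, which proves Theorem 1. ∎
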